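\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\D{\mathbb{D}}
\newcommand\Qb{\overline{\mathbb{Q}}}
\newcommand\eps{\epsilon}
\newcommand\om{\omega}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Computation of elementary integrals on higher genus curves in polynomial time}
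\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that one can decide in deterministic polynomial time whether an algebraic function with algebraic coefficients has an elementary primitive, and write such a primitive down when it exists. The degree, the genus, the number field and the coefficients are all part of the input. We also decide in polynomial time whether a divisor on a curve is torsion, and compute its order. The known bounds for these problems were exponential in the genus. The proof rests on Green functions attached to one small disc of the curve, which we build at every place of the number field with the help of Abel's theorem. They show that the reduced divisor of a torsion class has polynomial size.
\end{abstract}

\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{\emph{Keywords}: Integration in finite terms, Higher genus, Abel-Jacobi, Green functions, Pell-Abel equation}
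\footnotetext{\emph{2020 Mathematics Subject Classification}: 68W30, 12H05, 14Q05, 14G40, 30F15}
\renewcommand{\thefootnote}{\arabic{footnote}}
\tableofcontents

\section{Introduction}

Integrals of algebraic functions occur in mechanics, conformal mapping and approximation theory, and evaluating them in closed form is one of the oldest tasks of computer algebra. Let $X$ be a curve $F(x,y)=0$ over a number field $K$, and let $\om=\varphi(x,y)\,dx$ be a rational differential on $X$. How fast can one decide whether
\begin{equation}\label{eq_liouville}
\om=df+\sum_{j}c_j\frac{du_j}{u_j}\quad\text{ for some }c_j\in\Qb\text{ and }f,u_j\in\Qb(X)\ ?
\end{equation}
By Liouville's theorem \cite[Th. 5.5.3]{Br}, \eqref{eq_liouville} holds exactly when $\int\om$ is elementary, that is, expressible through algebraic functions, exponentials and logarithms.

The question goes back to Abel \cite{Ab}, who related hyperelliptic integrals to the polynomial Pell equation. Its core is to recognize whether a divisor $D$ of degree zero is \emph{torsion}, meaning that $ND$ is the divisor of a function for some $N\geq1$. Hardy \cite{Ha} doubted that a general method could exist. Risch \cite{Ri} found one by bounding $N$ through reduction modulo primes (see also \cite{BD}), and it was developed into algorithms by Davenport \cite{Da} and Trager \cite{Tr}.

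These algorithms meet three exponential costs. They work in the field generated by all the residues of $\om$, whose degree may be factorial in the number of poles. They search for $N$ up to a bound that is exponential in the genus $g$. Finally, they compute multiples of $D$, or a function with divisor $ND$, and these can be exponentially large.

The closest result we know is that of Combot \cite{Co}. For superelliptic integrals $\int P/(QS^{1/k})\,dx$ of degree $d$ and height $h$ he obtains $(kd)^{2g+O(1)}h^{g+1}$ operations, assuming that the residues are generic and using a probabilistic torsion test. The torsion problem is also the hard case in the recent work of Blake \cite{Bl} on radical extensions. We know of no published polynomial bound, even for the curves $y^2=\phi(x)$.

This paper has two aims:
\begin{itemize}
\item[1) ] We remove the three exponential costs, for all curves and all differentials, with a deterministic algorithm.
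\item[2) ] We prove the estimate that makes this possible: the reduced representative of a divisor class has size polynomial in the size of the curve and in the canonical height of the class.
\end{itemize}

Our starting point is the work of Nahon and Oudet \cite{NO} on the approximation of harmonic functions, from which we take two ideas. The first is that the obstruction to prescribing the divisor of a function lies in a compact group, the Jacobian, so by Abel's theorem it can be absorbed by extra zeros and poles inside any small disc. We use this over $p$-adic fields. The second is to obtain the harmonic function with given logarithmic poles by correcting periods with holomorphic forms, the periods being computed from piecewise polynomial approximations. The constants of \cite{NO} depend on the surface in a non-explicit way, and we need them to be polynomial.

\subsection{Main result}

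The method has four steps.
\begin{itemize}
\item[1) ] We fix a point $O$ of $X$ and, at each place of $K$, a small disc around $O$. We construct the Green function relative to the boundary of this disc. It is bounded above by $4$ at the archimedean places and by $0$ at the others, whatever the genus.
\item[2) ] The sum of these Green functions controls the height of Riemann-Roch spaces. With Siegel's lemma, this lets us halve the height of a divisor without changing its class up to sign, until the height is small.
\item[3) ] We read a candidate for the order of a divisor from the conjugate periods of a harmonic function. We check it exactly by repeated doubling, and step 2 keeps the intermediate divisors small.
\item[4) ] We split the residues of $\om$ into integer divisors with an orthogonal projection, which can be computed by handling two poles at a time.
\end{itemize}

Polynomials are written densely and integers in binary, and time is counted in bit operations.

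\begin{theorem}\label{mr_integration}
There is a deterministic polynomial time algorithm which, given a number field $K$, an irreducible $F\in K[x,y]$ with $\deg_yF\geq1$ and a differential $\om$ on the curve $F=0$, decides whether $\int\om$ is elementary. If it is, the algorithm returns a formula
\[\int\om=f+\sum_jc_j\log u_j\]
with polynomially many terms, each defined over a number field of polynomial size.
\end{theorem}

If $F$ factors over $\Qb$, its components are conjugate and the answer is the same on each; the formula is given on one of them. The main step is the following.

\begin{theorem}\label{mr_torsion}
There is a deterministic polynomial time algorithm which, given a geometrically irreducible plane curve over $K$ and a $K$-rational divisor $D$ of degree zero on its smooth projective model, with multiplicities in binary, decides whether $D$ is torsion. If it is, the algorithm returns its order $N$ and functions $u_0,\dots,u_{J-1}$ such that
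\begin{equation}\label{eq_certificate}
ND=\sum_{j<J}2^j\dv u_j.
\end{equation}
\end{theorem}

\begin{corollary}\label{mr_abel}
The following can be done in deterministic polynomial time.
\begin{itemize}
\item[(a) ] Given a squarefree $\phi\in K[x]$ of positive even degree, decide whether the Pell-Abel equation $U^2-\phi V^2=1$ has a solution in $\C[x]$ with $V\neq0$, and find the least degree of $U$.
\item[(b) ] Given $\om$ as in theorem \ref{mr_integration}, decide whether $dz=z\,\om$ has a nonzero algebraic solution.
\end{itemize}
\end{corollary}

The last statement uses the pointed models of subsection \ref{subsec_model}, the reduced divisor $R(D)$ of subsection \ref{subsec_reduced} and the quadratic form $q$ of subsection \ref{subsec_global}. This form is a normalization of the N\'eron-Tate height, although we do not use that fact. It vanishes on torsion divisors. We write $q^+=\max(q,0)$.

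\begin{theorem}\label{mr_size}
Let $X$ be given by a pointed model of size $s$ over $K$. For every $K$-rational divisor $D$, the size of $R(D)$ is at most $\poly(s,q^+(D))$.
\end{theorem}

\begin{remark}
Several ingredients have predecessors.
\begin{itemize}
\item Expansions like \eqref{eq_certificate}, the doubling scheme behind them, and the use of traces to avoid the splitting field in the generic case are due to Combot \cite{Co}. The view of linear relations between conjugate numbers as a submodule of a permutation module is found in \cite{Gi}.
\item Our pairing is an elementary variant of those of Arakelov \cite{Ar} and Zhang \cite{Zh}, and lemma \ref{lem_subspace} plays the role of the Riemann-Roch theorem of Faltings \cite{Fa}. Rumely \cite{Ru} already used the compactness of $p$-adic Jacobians in potential theory.
\item Edixhoven, Couveignes and their coauthors \cite{EC} combined height bounds for torsion divisors with numerical approximation on modular curves. Naive and canonical heights are compared on hyperelliptic Jacobians in \cite{Ho,MS}. For the numerical computation of periods see \cite{DvH}.
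\end{itemize}
We have not optimized the exponents or implemented the algorithm.
\end{remark}

\subsection{Organisation of the paper}

Section \ref{sec_facts} fixes the representation of curves and divisors and recalls the results we quote. Section \ref{sec_green} constructs the Green functions, and section \ref{sec_size} proves theorem \ref{mr_size}. Section \ref{sec_comp} describes the algorithms and proves theorems \ref{mr_integration} and \ref{mr_torsion} and the corollary. The numerical estimate that they need is proved in section \ref{sec_periods}.

\section{Some facts and notations on curves over number fields}\label{sec_facts}

\subsection{Sizes and heights}

Number fields are subfields of $\Qb\subset\C$, given by the minimal polynomial of a generator and an approximation that isolates it. The \emph{size} of an object is the length of its description. We write $\poly(\cdot)$ for a polynomial bound with absolute coefficients, which may change from line to line.

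The following take polynomial time: linear algebra over $K$, factoring in $K[x]$ and $K[x,y]$ (see \cite{La,Le}), forming the compositum of two number fields, listing embeddings, and approximating algebraic numbers to a precision given in unary. We often use that the output of a polynomial time computation has polynomial size. For elements of $K$, the size and the absolute logarithmic height are each bounded by a polynomial in the other and in the size of $K$.

By a \emph{place} $v$ of a number field $L$ we mean an embedding of $L$ in $\Qb_p$, with $p\leq\infty$ and $\Qb_\infty=\C$. The symbol $\sum_v$ is the sum over all places divided by $[L:\Q]$, for any $L$ over which the objects involved are defined. Put $\eps_v=1$ if $p=\infty$ and $\eps_v=0$ otherwise. Then $\sum_v\eps_v=1$, and $\sum_v\log|a|_v=0$ for $a\neq0$.

Vectors carry the maximum norm at finite places and the Euclidean norm at the others. A subspace $V\subset\Qb^{m+1}$ with basis $b_1,\dots,b_k$ has height $h(V)=\sum_v\log|b_1\wedge\dots\wedge b_k|_v$, and $h(b)$ is the height of the line spanned by $b$. If $\psi$ is a nonzero linear form on $V$, with operator norms $|\psi|_v$, then
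\begin{equation}\label{eq_kernel}
h(\ker\psi)=h(V)+\sum_v\log|\psi|_v.
\end{equation}
Indeed, if $b_1,\dots,b_{k-1}$ span the kernel and $\psi(b_k)=1$, the distance from $b_k$ to the kernel is $1/|\psi|_v$. We use a weak form of the absolute Siegel lemma.

\begin{theorem}[Roy-Thunder \cite{RT}]\label{th_siegel}
A subspace $V\subset\Qb^{m+1}$ of dimension $k\geq1$ contains a nonzero vector $b$ with $h(b)\leq h(V)/k+k$.
\end{theorem}

\subsection{Pointed models}\label{subsec_model}

\begin{definition}
A \emph{pointed model} over $K$ is an irreducible $F\in K[x,y]$ whose coefficients are algebraic integers and such that $F(0,0)=0$ and $F_y(0,0)=1$.
\end{definition}

Any input can be put in this form in polynomial time. Choose a small integer $x_0$ such that $F(x_0,\cdot)$ has $\deg_yF$ distinct roots, and adjoin a root $y_0$ to $K$. Keep the irreducible factor of $F$ through $(x_0,y_0)$, move this point to the origin and clear denominators. Then replace $F$ by $c^{-2}F(c^2x,cy)$, where $c=F_y(0,0)$.

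From now on $F$ is a pointed model of size $s$, the description of $K$ included, and $n=\deg_yF$. The origin is a smooth rational point, so $F$ is geometrically irreducible. Let $X$ be its smooth projective model, $g\leq\poly(s)$ the genus, and $O\in X(K)$ the point above the origin. The function $x$ is a local parameter at $O$, and there $y=\upsilon(x)$ is a power series whose coefficients are algebraic integers.

Let $\kappa\leq2^{\poly(s)}$ bound the sum of the moduli of the coefficients of $F$ under every complex embedding, and put
\[r=(4\kappa)^{-2},\qquad\ell=\log(1/r)\leq\poly(s).\]
Every monomial of $F-y$ is divisible by $x$ or by $y^2$. So $|F-y|\leq1/(4\kappa)$ for $|x|<4r$ and $|y|=1/(2\kappa)$. By Rouch\'e's theorem, $x\mapsto(x,\upsilon(x))$ is a chart of $X$ on $\{|x|<4r\}$ at every archimedean place.

\subsection{Points and Riemann-Roch spaces}

\begin{theorem}[Chistov \cite{Ch}, see also \cite{Wa}]\label{th_puiseux}
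Given a squarefree polynomial in $K[x,y]$ and an integer $m$ in unary, the Puiseux expansions of its roots at $x=0$ can be computed to order $m$ in polynomial time. Each one has its coefficients in a number field of polynomial size.
\end{theorem}

We name a point $P\in X(\Qb)$ by the minimal polynomial of $x(P)$ over $\Z$, or the symbol $\infty$, and by its rank in the computed list of branches above the roots of that polynomial. From this name, theorem \ref{th_puiseux} gives a field $K_P\supset K$ of polynomial size over which $P$ is defined, and the expansions of $x$ and $y$ at $P$ with coefficients in $K_P$. The image of $P$ under a $K$-embedding of $K_P$ is read from these expansions. A divisor is a list of named points with multiplicities. We never form the field generated by all its points.

As usual $L(E)=\{f:\dv f+E\geq0\}\cup\{0\}$. The next lemma follows the classical method of \cite{Coa}.

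\begin{lemma}\label{lem_rr}
The divisor, the expansions and the residues of a function or differential over $K$ can be computed in polynomial time. For a $K$-rational divisor $E=\sum n_PP$, a basis of $L(E)$ over $K$ can be computed in time polynomial in $s$, the size of $E$ and $\sum|n_P|$.
\end{lemma}

\begin{proof}
Let $a(x)$ be the leading coefficient of $F$ in $y$. Then $w=a(x)y$ is integral over $K[x]$; let $\Delta(x)$ be its discriminant. We write functions as $\sum_{i<n}d_i(x)w^i/d(x)$. Their zeros and poles lie above $\infty$, the roots of $d$ and the roots of the norm of the numerator, and have polynomially bounded orders. The divisor of $dx$ lies above $\infty$ and the roots of $\Delta$. So the first assertion follows from theorem \ref{th_puiseux}.

For the second, let $d$ be the product of the minimal polynomials of the finite $x(P)$, raised to the powers $|n_P|$. If $f\in L(E)$ then $d\cdot f$ is integral over $K[x]$, so $f=\sum_{i<n}d_iw^i/(d\Delta)$ with $d_i\in K[x]$. Cramer's rule, applied to the $n$ expansions at infinity, bounds the degrees of the $d_i$ polynomially. Membership in $L(E)$ is then a system of polynomially many linear conditions on the expansions above $\infty$ and the roots of $d\Delta$.
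\end{proof}

Put $L_m=L(mO)$. A function $f=\sum_{i\geq-m}a_ix^i$ of $L_m$ is determined by the vector $\mathbf a(f)=(a_{-m},\dots,a_0)$. We use this vector to define $h(f)$, and $h(V)$ for $V\subset L_m$. By lemma \ref{lem_rr},
\begin{equation}\label{eq_hLm}
h(L_m)\leq\poly(s,m).
\end{equation}

\subsection{Reduced divisors}\label{subsec_reduced}

For a divisor $D$ put $D^0=D-(\deg D)O$. Let $e$ be the least integer such that $L(D^0+eO)\neq0$. Then $0\leq e\leq g$, and this space is a line, spanned by some $f$. The \emph{reduced divisor}
\[R(D)=D^0+eO+\dv f\]
is effective of degree $e$ and does not contain $O$. It satisfies $R(D)^0\sim D^0$, it depends only on the class of $D^0$, and it is zero exactly when $D^0$ is principal. If $D$ is $K$-rational then so is $R(D)$, and lemma \ref{lem_rr} computes $R(D)$ and $f$.

\section{Construction of the Green functions}\label{sec_green}

Fix a local parameter $t_P\in\Qb(X)$ at each point $P\in X(\Qb)$, with $t_O=x$. At points that are not algebraic, any local parameter will do. The leading coefficient of a nonzero function $f$ at $P$ is $f^*(P)=(f/t_P^{\ord_Pf})(P)$. Put $c_m=(m+1)(\ell+5)$.

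\begin{proposition}\label{prop_green}
Let $v$ be a place, with values in $C=\Qb_p$. There are a multiplicative function $\|\cdot\|_v>0$ on $C(X)^*$ and a symmetric function $G_v:X(C)^2\to\R$ such that:
\begin{itemize}
\item[(i) ] For every $f\in C(X)^*$ and every $P$,
\[\log|f^*(P)|_v=\log\|f\|_v+\sum_Q\ord_Q(f)\,G_v(P,Q).\]
\item[(ii) ] $G_v(P,Q)\leq4\eps_v$ for $P\neq Q$, $\ G_v(P,O)\leq0$ for $P\neq O$, and $G_v(O,O)=\eps_v\ell$.
\item[(iii) ] $\big|\log\|f\|_v-\log|\mathbf a(f)|_v\big|\leq\eps_vc_m$ for every nonzero $f\in L_m\otimes C$.
\end{itemize}
\end{proposition}

We prove this in the next two subsections, where we omit the index $v$.

\subsection{Archimedean places}

Let $\mu$ be the uniform probability measure on the circle $|x|=r$ of the chart at $O$. Put $\log\|f\|=\int\log|f|\,d\mu$, and let $G(\cdot,Q)$ be the solution of
\[\Delta G(\cdot,Q)=2\pi(\delta_Q-\mu),\qquad\int G(\cdot,Q)\,d\mu=0.\]
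It is symmetric by Green's identity. On the diagonal we use the regularized value $G(Q,Q)=\lim_{P\to Q}\big(G(P,Q)-\log|t_Q(P)|\big)$. Away from the zeros and poles of $f$, the two sides of (i) differ by a function that extends harmonically to $X$ and has zero mean. So (i) holds there, and at the remaining points by passing to the limit.

The function $G(\cdot,O)$ equals $\log(|x|/r)$ inside the circle and $0$ elsewhere. This gives the last two assertions of (ii).

For the first, give $G(\cdot,Q)$ the value $-\infty$ at $Q$. It is subharmonic off the circle, so it reaches its maximum $M$ at a point $x_0$ of the circle. The function
\[w=M+\log3-G(\cdot,Q)-\log^+(|x|/r)\]
is superharmonic and nonnegative on $\{|x|\leq3r\}$, and $w(x_0)=\log3$. The disc of centre $x_0$ and radius $2r$ contains $\{|x|<r\}$, and the circular means of $w$ decrease with the radius. Hence
\[\log3\geq\frac1{4\pi r^2}\int_{|x|<r}w\geq\frac14\int w\,d\mu=\frac{M+\log3}4,\]
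and $M\leq3\log3<4$.

For (iii), let $\Lambda$ be the maximum of $|f|$ on the circle. By (i) and (ii), $\|f\|\leq\Lambda\leq e^{4m}\|f\|$. Cauchy's inequality gives $|a_i|\leq\Lambda$ for $i\leq0$. The maximum principle outside the circle gives $|f|\leq\Lambda$ on $|x|=3r$, so $\sum_{i>0}|a_i|r^i\leq\Lambda/2$. Therefore
\[(m+1)^{-1/2}|\mathbf a(f)|\leq\Lambda\leq2r^{-m}(m+1)^{1/2}|\mathbf a(f)|,\]
and (iii) follows.

\subsection{Finite places}

Here the disc is $\D=\{(a,\upsilon(a)):a\in C,\ |a|<1\}$. Let $\mathfrak o$ be the ring of integers of a large enough finite extension of $\Q_p$. Polynomials in $x,y$ expand at $O$ as elements of $\mathfrak o[[x]][1/p]$. The Gauss norm $\|\sum a_ix^i\|=\max|a_i|$ on this ring extends to an absolute value on $C(X)$. By Weierstrass preparation, every nonzero function factors as
\begin{equation}\label{eq_preparation}
f=c\,U(x)\prod_{Q\in\D}(x-x(Q))^{\ord_Qf},\qquad|c|=\|f\|,\quad U\in\mathfrak o[[x]]^*.
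\end{equation}
In particular the reduction of $f/c$ is a Laurent series of order $\sum_{Q\in\D}\ord_Qf$. If $f\in L_m\otimes C$, this order is at most $0$ and $f/c\in x^{-m}\mathfrak o[[x]]$. So $\|f\|=|\mathbf a(f)|$, which is (iii).

\begin{lemma}\label{lem_max}
If all the poles of $f$ lie in $\D$, then $|f(P)|\leq\|f\|$ for $P\notin\D$. If its zeros also lie in $\D$, equality holds.
\end{lemma}

\begin{proof}
Suppose that $|f(P)|>\|f\|$. Then $1-f/f(P)$ has reduction $1$, so it has as many zeros as poles in $\D$. All its poles lie in $\D$, so all its zeros do too. But it vanishes at $P$, a contradiction. For the second assertion apply the first to $1/f$.
\end{proof}

The next lemma is the $p$-adic form of the argument of \cite[sec. 4]{NO}.

\begin{lemma}\label{lem_abel}
For every $Q\notin\D$ there are an integer $M\geq1$ and a function $f_Q$ such that $\dv f_Q-MQ$ is supported in $\D$.
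\end{lemma}

\begin{proof}
This is clear if $g=0$. Otherwise, since $\D$ is infinite, we can choose $P_1,\dots,P_g\in\D$ at which no nonzero holomorphic form vanishes simultaneously. Let $k$ be a finite extension of $\Q_p$ over which $X$, these points and $Q$ are defined. The map $(z_1,\dots,z_g)\mapsto[\sum_j(z_j-P_j)]$ to the Jacobian has invertible differential at $(P_1,\dots,P_g)$. So the image of $\D(k)^g$ contains a neighbourhood of $0$ in the group of $k$-points of the Jacobian. This group is compact, so the neighbourhood contains a positive multiple of $[Q-O]$. Hence $MQ-MO\sim\sum_j(z_j-P_j)$ with $z_j\in\D$.
\end{proof}

We define
\[G(P,Q)=\begin{cases}
\log|(x-x(Q))^*(P)|&\text{ if }P,Q\in\D,\\
\frac1M\log\big(|f_Q^*(P)|/\|f_Q\|\big)&\text{ if }P,Q\notin\D,\\
0&\text{ otherwise.}\end{cases}\]
By lemma \ref{lem_max}, this does not depend on the choice of $f_Q$, and (ii) holds. For $P\in\D$, (i) follows from \eqref{eq_preparation}. For $P\notin\D$, take a common $M$ and apply the equality case of lemma \ref{lem_max} to $f^M\prod_{Q\notin\D}f_Q^{-\ord_Qf}$.

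Symmetry is clear unless $P$ and $Q$ are distinct and outside $\D$. Weil reciprocity states that $\prod_Af^*(A)^{\ord_A\tilde f}\tilde f^*(A)^{-\ord_Af}=\pm1$ for any two nonzero functions $f,\tilde f$. Inserting (i), we get
\[\sum_{A,A'}\ord_A(\tilde f)\ord_{A'}(f)\big(G(A,A')-G(A',A)\big)=0.\]
For $\tilde f=f_P$ and $f=f_Q$, all terms vanish except possibly the one with $(A,A')=(P,Q)$. So this one vanishes too, and proposition \ref{prop_green} is proved.

\subsection{The global pairing}\label{subsec_global}

For $P,Q\in X(\Qb)$ and $f\in\Qb(X)^*$, put
\[(P,Q)=-\sum_vG_v(P,Q),\qquad H(f)=\sum_v\log\|f\|_v.\]
These sums are finite, for the following reasons. The function $f$ is a quotient of two nonzero series with integral coefficients, so $\|f\|_v=1$ for almost all $v$. A point $P\neq O$ lies in only finitely many of the discs, so $G_v(P,O)=0$ for almost all $v$. If $P,Q,O$ are distinct, take $f\in L_m$ with $f(Q)=0\neq f(P)$. For almost all $v$, (i) says that a sum of nonpositive terms is zero, whence $G_v(P,Q)=0$. The diagonal case follows from (i) for $f=t_P$.

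Extend the pairing bilinearly to divisors with rational coefficients. By (ii),
\begin{equation}\label{eq_positivity}
(P,Q)\geq-4\ \text{ if }P\neq Q,\qquad(P,O)\geq0\ \text{ if }P\neq O,\qquad(O,O)=-\ell.
\end{equation}
By (i) and the product formula,
\begin{equation}\label{eq_product}
(P,\dv f)=H(f)\quad\text{ for every point }P.
\end{equation}
So principal divisors, and therefore torsion divisors, are orthogonal to every divisor of degree zero. We define
\[q(D)=-(D^0,D^0),\qquad H(D)=(D^0,O).\]
The number $q(D)$ is unchanged when a rational multiple of a torsion divisor is added to $D$. The function $H$ is additive, with $H(O)=0$ and $H(P)=(P,O)+\ell$ for $P\neq O$. It is thus nonnegative on effective divisors. Finally, if $f\in L_m$ and $\dv f=Z-mO$, then \eqref{eq_product} and (iii) give
\begin{equation}\label{eq_heightfunction}
H(f)=H(Z)\geq0,\qquad|H(f)-h(f)|\leq c_m.
\end{equation}

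\section{Proof of the main size estimate}\label{sec_size}

We first bound the height of a Riemann-Roch space, then use this bound to reduce the height of a divisor.

\subsection{Height of Riemann-Roch spaces}

\begin{lemma}\label{lem_self}
For every $Q\neq O$ we have $(Q,Q)\leq2(g+1)(Q,O)+\poly(s)$.
\end{lemma}

\begin{proof}
Lemma \ref{lem_rr} gives a nonconstant $t\in L_{g+1}$ with $H(t)\leq\poly(s)$. Let $f=t-t(Q)$. By (i) and (ii),
\[\log|t(Q)|_v\leq\log\|t\|_v-(g+1)G_v(Q,O)+4(g+1)\eps_v.\]
Since $G_v(Q,O)\leq0$, the triangle inequality for $\mathbf a(f)$ and (iii) give the same bound for $\log\|f\|_v$, up to $\eps_v\poly(s)$. So $H(f)\leq(g+1)(Q,O)+\poly(s)$.

Write $\dv f=jQ+Z-(g+1)O$, with $j\geq1$ and $Z$ effective, not containing $Q$. By \eqref{eq_product} and \eqref{eq_positivity},
\[j\,(Q,Q)\leq H(f)+(g+1)(Q,O)+4(g+1).\]
The right-hand side is nonnegative, so it also bounds $(Q,Q)$.
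\end{proof}

\begin{lemma}\label{lem_subspace}
Let $E$ be an effective divisor of degree $e$, defined over $\Qb$ and not containing $O$. Let $m=e+5g$. Then $V=L(mO-E)$ has dimension $4g+1$, and
\[h(V)\leq(6g+1)H(E)+\tfrac12q(E)+\poly(s,e).\]
\end{lemma}

\begin{proof}
Write $E=Q_1+\dots+Q_e$ and $V_j=L(mO-Q_1-\dots-Q_j)$. By Riemann-Roch, $\dim V_j=m-j+1-g$. So $V_j$ is the kernel of the nonzero form
\[\psi_j:f\in V_{j-1}\mapsto\big(f/t_{Q_j}^{\,k_j}\big)(Q_j),\qquad k_j=\#\{i<j:Q_i=Q_j\}.\]
If $\psi_j(f)\neq0$, then $\psi_j(f)=f^*(Q_j)$ and $\dv f=Q_1+\dots+Q_{j-1}+Z-mO$, where $Z$ is effective, has degree at most $m$ and does not contain $Q_j$. Proposition \ref{prop_green} therefore gives
\[\log|\psi_j|_v\leq\sum_{i<j}G_v(Q_j,Q_i)-mG_v(Q_j,O)+\eps_v(4m+c_m).\]
We sum over $v$ and $j$, using \eqref{eq_kernel} and \eqref{eq_hLm}:
\[h(V)\leq m(E,O)-\sum_{i<j}(Q_i,Q_j)+\poly(s,e).\]
By the definition of $q$,
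\[2\sum_{i<j}(Q_i,Q_j)=(E,E)-\sum_j(Q_j,Q_j)=2e(E,O)+e^2\ell-q(E)-\sum_j(Q_j,Q_j).\]
With lemma \ref{lem_self} we obtain $h(V)\leq(m-e+g+1)(E,O)+\frac12q(E)+\poly(s,e)$. Finally $m-e=5g$ and $(E,O)\leq H(E)$.
\end{proof}

\subsection{From Riemann-Roch spaces to reduced divisors}

\begin{proof}[Proof of theorem \ref{mr_size}]
Let $\mathcal E$ be the set of effective divisors $E$ over $\Qb$, of degree at most $5g$ and not containing $O$, such that $E^0\sim D^0$ or $E^0\sim-D^0$. It contains $R(D)$ and $R(-D)$, and $q(E)=q(D)$ for all $E\in\mathcal E$. Write $q^+=q^+(D)$.

We claim that some $E\in\mathcal E$ satisfies $H(E)\leq2q^++\poly(s)$.

\begin{proof}[Proof of the claim]
Let $E\in\mathcal E$, with $m$ and $V$ as in lemma \ref{lem_subspace}. By theorem \ref{th_siegel} and \eqref{eq_heightfunction}, there is a nonzero $f\in V$ with
\[H(f)\leq\frac{6g+1}{4g+1}H(E)+q^++\poly(s).\]
Its divisor of zeros is $E+E'$, where $E'$ is effective of degree at most $5g$ and $E'^0\sim-E^0$. So $E'\in\mathcal E$. Since $H(f)=H(E)+H(E')$,
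\[H(E')\leq\tfrac12H(E)+q^++\poly(s).\]
Taking the infimum over $\mathcal E$, on which $H\geq0$, proves the claim.
\end{proof}

For $E\in\mathcal E$, let $f_E$ be the nonzero element of $V$ with the least pole order at $O$, normalized by $f_E^*(O)=1$. Its divisor of zeros is $E+R(-E)$. The line spanned by $f_E$ is obtained from $V$ by passing repeatedly to the kernel of the first coordinate of $\mathbf a$ that does not vanish identically. Coordinates have norm at most $1$ at every place, so \eqref{eq_kernel} gives $h(f_E)\leq h(V)$. By lemma \ref{lem_subspace} and \eqref{eq_heightfunction},
\begin{equation}\label{eq_step}
\max\big(h(f_E),H(R(-E))\big)\leq\poly(s)\,\big(1+H(E)+q^+\big).
\end{equation}
Starting from the divisor given by the claim, one or two applications of \eqref{eq_step} bound $H(R(D))$ by $\poly(s,q^+)$. One more bounds $h(f_{R(D)})$ in the same way.

The vector $\mathbf a(f_{R(D)})$ is $K$-rational and has a coordinate equal to $1$. Its coordinates therefore have height, and hence size, at most $\poly(s,q^+)$. From them we can express $f_{R(D)}$ in the computed basis of $L_m$ and compute its divisor by lemma \ref{lem_rr}. So this divisor has size at most $\poly(s,q^+)$, and $R(D)$ is a part of it.
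\end{proof}

To apply the theorem we need to bound $q$ on divisors with small coefficients.

\begin{lemma}\label{lem_small}
Let $S$ be a list of points of size at most $s$. If a divisor $T$ supported on $S$ has rational coefficients in $[-1,1]$, then $|q(T)|\leq\poly(s)$.
\end{lemma}

\begin{proof}
It is enough to bound $|(P,Q)|$ for $P,Q\in S\cup\{O\}$, and we may assume $P\neq O$. We work over $K_PK_Q$, which has polynomial size. All functions below are found by lemma \ref{lem_rr}, so they satisfy $H(f)\leq\poly(s)$.

A nonzero $f\in L((g+1)O-P)$ gives $0\leq(P,O)\leq H(P)\leq H(f)$.

Next let $Z$ be an effective divisor over this field, of polynomial size and degree, which does not contain $P$. Let $m=\deg Z+2g$. Linear systems of degree $2g$ have no base point, so some $f\in L(mO-Z)$ has $f(P)\neq0$. By \eqref{eq_product} and \eqref{eq_positivity},
\[-4\deg Z\leq(P,Z)\leq H(f)+m(P,O)+4m\leq\poly(s).\]
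Taking $Z=Q$ settles the case $P\neq Q$.

Finally, some $f\in L((2g+1)O-P)$ has a simple zero at $P$. Writing $\dv f=P+Z-(2g+1)O$, we get $(P,P)=H(f)+(2g+1)(P,O)-(P,Z)$, and each term has just been bounded.
\end{proof}

\section{Computational approach}\label{sec_comp}

In this section $s$ is the size of the whole input, after passing to a pointed model. We use the given embedding $K\subset\C$.

\subsection{Approximation of the conjugate periods}

Let $D=\sum n_PP$ be a $K$-rational divisor of degree zero with support $S$. The function $\sum n_PG(\cdot,P)$ is harmonic on $X(\C)\setminus S$ with logarithmic poles along $D$. Up to a constant, it is a linear combination of the functions $\log|\widehat\sigma_{v,w}|$ of \cite{NO}. Let $\eta_D$ be twice its $(1,0)$-differential. This is the only meromorphic differential with simple poles, residue divisor $D$ and purely imaginary periods.

\begin{proposition}\label{prop_periods}
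There are cycles $\gamma_1,\dots,\gamma_I$ generating $H_1(X(\C)\setminus S,\Z)$, with $I\leq\poly(s)$, such that the real numbers
\[\beta_i=\frac1{2\pi\sqrt{-1}}\int_{\gamma_i}\eta_D\]
can be computed within $2^{-b}$ in time $\poly(s,b)$.
\end{proposition}

The proof is postponed to section \ref{sec_periods}. We make two comments.
\begin{itemize}
\item[1) ] The divisor $ND$ is principal if and only if every $N\beta_i$ is an integer. Indeed, if $ND=\dv u$ then $du/u=N\eta_D$ by uniqueness. Conversely, if the $N\beta_i$ are integers then $\exp(N\int\eta_D)$ is a meromorphic function with divisor $ND$.
\item[2) ] An approximation cannot prove that $\beta_i$ is rational. We only use it to produce a candidate for $N$, which is then checked exactly.
\end{itemize}

\subsection{Torsion divisors}

\begin{proof}[Proof of theorem \ref{mr_torsion}]
By theorem \ref{mr_size} and lemma \ref{lem_small}, there is a bound $B=\poly(s)$ with the following property.
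\begin{itemize}
\item[$(*)$] If $D$ is torsion, and a $K$-rational divisor $E$ supported on $S$ differs from a rational multiple of $D$ by coefficients in $[-1,1]$, then $R(E)$ has size at most $B$.
\end{itemize}
The polynomial is absolute, so the algorithm can compute $B$.

\emph{Finding a candidate.} Suppose that $D$ is torsion of order $N$. The divisors $R(jD)$, $0\leq j<N$, are distinct and have size at most $B$, so $N\leq2^{B+1}$. By comment 1, the $\beta_i$ are rational and $N$ is their least common denominator. We compute the $\beta_i$ within $2^{-2B-4}$. For each $i$, at most one fraction with denominator at most $2^{B+1}$ is this close to the computed value, and continued fractions find it. If there is none for some $i$, we answer that $D$ is not torsion. Otherwise we call $N$ the least common denominator of these fractions. It has polynomial size, and it is the order of $D$ if $D$ is torsion.

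\emph{Checking the candidate.} Choose $J\leq\poly(s)$ with $N|n_P|<2^J$ for all $P$. Let $D_j$ be obtained from $2^{-j}ND$ by truncating each coefficient towards zero. These divisors are $K$-rational, $D_0=ND$, $D_J=0$, and $D_j-2D_{j+1}$ has coefficients in $\{-1,0,1\}$. Starting from $R_J=0$, we compute for $j=J-1,\dots,0$ the reduced divisor $R_j=R(D_j)$ and a function $u_j\in K(X)$ from
\begin{equation}\label{eq_doubling}
(2R_{j+1}+D_j-2D_{j+1})^0=R_j^0+\dv u_j.
\end{equation}
If some $R_j$ has size greater than $B$, we stop and answer that $D$ is not torsion. This is correct by $(*)$. So each step applies lemma \ref{lem_rr} to a divisor of polynomial size and with polynomially bounded multiplicities, and the total time is polynomial.

Multiplying \eqref{eq_doubling} by $2^j$ and summing gives
\[ND=R_0^0+\sum_{j<J}2^j\dv u_j.\]
If $R_0=0$, then $D$ is torsion, so $N$ is its order and \eqref{eq_certificate} holds. If $R_0\neq0$, then $ND$ is not principal, so $D$ is not torsion.
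\end{proof}

\subsection{Decomposition of the residues}

Let $S$ now be the set of poles of $\om$, and let $\rho=\sum_{P\in S}\rho_PP$ be its residue divisor, with $\rho_P\in K_P$. The group $\mathcal G=\Gal(\Qb/K)$ permutes $S$, and $\rho_{\sigma P}=\sigma(\rho_P)$. Let $W$ be the smallest subspace of $\Q^S$ such that $\rho\in W\otimes\Qb$, and let $\Pi$ be the orthogonal projection onto $W$. By minimality, $W$ is stable under $\mathcal G$, so $\Pi$ commutes with $\mathcal G$. By the residue theorem, the elements of $W$ have degree zero.

\begin{lemma}\label{lem_projection}
The rational matrix $\Pi$ can be computed in polynomial time.
\end{lemma}

\begin{proof}
We find the $\mathcal G$-orbit of each pair $(P,Q)\in S^2$ by listing the $K$-embeddings of $K_PK_Q$. The indicator matrices of these orbits form a basis of the algebra $\mathcal A$ of rational matrices that commute with $\mathcal G$.

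For such an indicator matrix $T$, the coordinate $(T\rho)_P$ is a sum of residues $\rho_Q$ over a union of orbits of $\Gal(\Qb/K_P)$. The sum over one orbit $o$ containing $Q$ equals
\[\frac{\#o}{[K_PK_Q:K_P]}\Tr_{K_PK_Q/K_P}(\rho_Q).\]
So $(T\rho)_P\in K_P$ is computable in polynomial time. Linear algebra over $\Q$ then gives a basis of $\mathcal I=\{T\in\mathcal A:T\rho=0\}$.

The common kernel of $\mathcal I$ in $\Q^S$ contains $W$, by minimality of $W$. It is contained in $W$, because $1-\Pi\in\mathcal I$. So we obtain $W$, and then $\Pi$.
\end{proof}

Let $\nu$ be a common denominator of the entries of $\Pi$. For $Q\in S$, the divisor $D_Q=\nu\,\Pi(Q)$ has integer coefficients, degree zero and polynomial size. We have $D_{\sigma Q}=\sigma D_Q$, so $D_Q$ is rational over $K_Q$. Since $\rho=\Pi\rho$,
\begin{equation}\label{eq_residues}
\rho=\frac1\nu\sum_{Q\in S}\rho_QD_Q.
\end{equation}

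\subsection{Elementary primitives}

\begin{proof}[Proof of theorem \ref{mr_integration}]
Call a differential \emph{logarithmic} if it has the form $\sum c_j\,du_j/u_j$. After regrouping, we may always assume that the $c_j$ are linearly independent over $\Q$. Each $\dv u_j$ is then supported within the support of the residue divisor $\sum c_j\dv u_j$. In particular a logarithmic differential is determined by its residue divisor.

Suppose that \eqref{eq_liouville} holds. Then $\rho=\sum c_j\dv u_j$, so $W$ lies in the rational span of the $\dv u_j$, and every $D_Q$ is torsion. We therefore apply theorem \ref{mr_torsion} over $K_Q$ to $D_Q$, for one point $Q$ in each $\mathcal G$-orbit of $S$. If one of these divisors is not torsion, the integral is not elementary.

Otherwise we obtain $N_QD_Q=\sum_j2^j\dv u_{Q,j}$ with $u_{Q,j}\in K_Q(X)$. Let $o_Q$ be the cardinality of the orbit of $Q$, and put
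\begin{equation}\label{eq_theta}
\theta=\sum_{Q}\ \sum_{\sigma}\ \sum_j\frac{2^j\,o_Q\,\sigma(\rho_Q)}{\nu N_Q[K_Q:K]}\,\frac{d\,\sigma(u_{Q,j})}{\sigma(u_{Q,j})},
\end{equation}
where $Q$ runs over the chosen points and $\sigma$ over the $K$-embeddings of $K_Q$. The sums over $\sigma$ are traces, so $\theta$ is defined over $K$ and is computable in polynomial time. By \eqref{eq_residues} its residue divisor is $\rho$. So $\theta$ is the only possible logarithmic part, and \eqref{eq_liouville} holds if and only if $\om-\theta$ is exact.

The poles of $\theta$ are simple and lie in $S$. So a rational primitive $f$ of $\om-\theta$ must lie in $L(E)$, where $E$ is the polar divisor of $\om$. We compute $L(E)$ by lemma \ref{lem_rr} and solve the linear system $df=\om-\theta$ over $K$. If there is no solution, the integral is not elementary. If there is one, then $f$ and \eqref{eq_theta} give the required formula.
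\end{proof}

\begin{proof}[Proof of corollary \ref{mr_abel}]
(a) Let $\infty_\pm$ be the two points at infinity of $y^2=\phi(x)$. They are defined over an extension of $K$ of degree at most $2$. Up to a constant factor, the functions $U+yV$ with $U^2-\phi V^2=1$ and $V\neq0$ are the nonconstant functions with divisor $\pm N(\infty_+-\infty_-)$, and then $N=\deg U$. So we apply theorem \ref{mr_torsion} to $\infty_+-\infty_-$.

(b) Taking the norm of a solution shows that one exists if and only if $N\om=du/u$ for some $N\geq1$ and $u\in\Qb(X)$. This holds exactly when the residues of $\om$ are rational, the $D_Q$ are torsion and $\om=\theta$.
\end{proof}

\section{Convergence of the period approximation}\label{sec_periods}

It remains to prove proposition \ref{prop_periods}. By lemma \ref{lem_rr} we can compute, over $K$, a differential $\xi$ with simple poles and residue divisor $D$, and a basis $\alpha_1,\dots,\alpha_g$ of holomorphic differentials. We put the basis in echelon form at $O$:
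\[\alpha_j=(x^{n_j}+\cdots)\,dx,\qquad0\leq n_1<\dots<n_g\leq2g-2.\]
Let $\Sigma\subset\C$ consist of $0$, the finite values of $x$ on $S$, the roots of $a\Delta$ (see lemma \ref{lem_rr}), and the roots of the denominators of $\xi/dx$ and the $\alpha_j/dx$. It has at most $\poly(s)$ elements, each of polynomial size. So for some $\delta\geq2^{-\poly(s)}$ with $\delta\leq1$, they have modulus at most $1/\delta$ and mutual distances at least $\delta$.

\begin{lemma}\label{lem_graph}
One can compute in polynomial time a connected graph $\Gamma\subset\C\setminus\Sigma$, with straight edges and Gaussian rational vertices, such that $\pi_1(\Gamma)\to\pi_1(\C\setminus\Sigma)$ is onto, $\dist(\Gamma,\Sigma)\geq2^{-\poly(s)}$, and each edge has length at most a quarter of its distance to $\Sigma$.
\end{lemma}

\begin{proof}
Two points of $\Sigma$ differ by at least $\delta/2$ in their real or imaginary parts. So we can separate them by a vertical or horizontal line, with a short dyadic coordinate, at distance at least $\delta/(16\#\Sigma)$ from $\Sigma$. Take one line for each pair, cut the lines at the boundary of a centred square of side about $4/\delta$, and add this boundary. Each cell of the resulting grid contains at most one point of $\Sigma$, which gives the surjectivity.

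Now bisect every edge that violates the length condition, and repeat. An interval of length $t$ is bisected only if it lies within $4t$ of $\Sigma$. So each original edge has $O(\#\Sigma)$ bisected intervals in each generation, and there are at most $\poly(s)$ generations.
\end{proof}

\begin{lemma}\label{lem_integrals}
There are cycles $\gamma_1,\dots,\gamma_I$ generating $H_1(X(\C)\setminus S,\Z)$, with $I\leq\poly(s)$, along which the integrals of $\xi$ and the $\alpha_j$ are bounded by $2^{\poly(s)}$ and can be computed within $2^{-b}$ in time $\poly(s,b)$.
\end{lemma}

\begin{proof}
Let $[z,z']$ be an edge of $\Gamma$. On the disc of centre $z$ and radius $\frac12\dist(z,\Sigma)$, the $n$ branches of $y$, $\xi/dx$ and $\alpha_j/dx$ are holomorphic. They are bounded by $2^{\poly(s)}$, since on this disc $|x|\leq2^{\poly(s)}$ and the denominators have modulus at least $2^{-\poly(s)}$. The edge lies in the concentric disc of half the radius. By Cauchy's inequality, the Taylor polynomials of degree $b+\poly(s)$ give the values along the edge, and the integrals, within $2^{-b}$. These polynomials are computed by lemma \ref{lem_rr}.

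The $n$ values of $y$ above $z'$ are at least $2^{-\poly(s)}$ apart, so we can tell where each lift of the edge ends. This gives the graph $\tilde\Gamma=x^{-1}(\Gamma)$. By lemma \ref{lem_graph}, $\tilde\Gamma$ is connected and its fundamental group maps onto that of $x^{-1}(\C\setminus\Sigma)$, hence onto that of $X(\C)\setminus S$. We take for the $\gamma_i$ the fundamental cycles of a spanning tree of $\tilde\Gamma$.
\end{proof}

Let $\Omega$ be the real $I\times2g$ matrix of the $\R$-linear map
\[z\in\C^g\mapsto\Big(\Re\int_{\gamma_i}\sum_jz_j\alpha_j\Big)_{1\leq i\leq I}.\]

\begin{lemma}\label{lem_conditioning}
We have $\|(\Omega^t\Omega)^{-1}\|\leq2^{\poly(s)}$.
\end{lemma}

\begin{proof}
Up to complex conjugation, the rows of $\Omega$ generate the period lattice in $\C^g$. By Riemann's bilinear relations its covolume is $\det\Xi$, where $\Xi$ is the Gram matrix of the $\alpha_j$ for the product $\frac{\sqrt{-1}}2\int_X\alpha\wedge\overline{\alpha'}$. Each maximal minor of $\Omega$ is an integer multiple of this covolume, and one of them is nonzero. By the Cauchy-Binet formula, $\det(\Omega^t\Omega)\geq(\det\Xi)^2$.

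Now $\det\Xi$ is the product over $j$ of the squared distances from $\alpha_j$ to the span of $\alpha_{j+1},\dots,\alpha_g$. Each difference has leading term $x^{n_j}dx$ at $O$. Integrating over the disc $|x|<r$ alone, we get
\[\det\Xi\geq\prod_{j=1}^g\frac{\pi r^{2n_j+2}}{n_j+1}\geq2^{-\poly(s)}.\]
The entries of $\Omega$ are at most $2^{\poly(s)}$, so Cramer's rule gives the result.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop_periods}]
The difference $\xi-\eta_D$ is holomorphic, say $\xi-\eta_D=\sum_jz_j\alpha_j$. The periods of $\eta_D$ are imaginary, so $\Omega z=\zeta$ with $\zeta=(\Re\int_{\gamma_i}\xi)_i$. Hence $z$ is the least square solution $(\Omega^t\Omega)^{-1}\Omega^t\zeta$. If $g=0$ there is no correction to make.

By lemmas \ref{lem_integrals} and \ref{lem_conditioning}, computing the integrals within $2^{-b-\poly(s)}$ determines $z$ accurately enough to obtain
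\[\int_{\gamma_i}\eta_D=\int_{\gamma_i}\xi-\sum_jz_j\int_{\gamma_i}\alpha_j\]
within $2^{-b}$. This takes time $\poly(s,b)$.
\end{proof}

\end{document}
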